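\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\un}{\underline}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Ann}{Ann}

\begin{document}
\title{Hilbert--Kunz limits and partial Euler--Poincar\'e characteristics in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
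\maketitle

\begin{abstract}
We prove that, over any Noetherian local ring containing $\mathbb Q$, the lengths of the Koszul homology modules with respect to the powers of an arbitrary multiplicity system have a leading term. In particular the characteristic zero Hilbert--Kunz limit
$\lim_n \ell(M/(x_1^n,\ldots,x_s^n)M)/n^{\dim M}$ always exists. For every system of parameters, the $k$-th Euler--Poincar\'e characteristic is asymptotic to a positive homogeneous function of the exponents, which is computed from local cohomology. The same method shows that $h^q(X,L^n)/n^{\dim X}$ converges for every $q$ and every line bundle $L$ on a projective variety $X$ of characteristic zero. An application to the local cohomology of powers of ideals is also given.
\end{abstract}

\section{Introduction}

Let $(R,\fm)$ be a Noetherian local ring and $M\neq 0$ a finitely generated $R$-module of dimension $d$. A sequence $\un x=(x_1,\ldots,x_s)$ in $\fm$ is a \emph{multiplicity system} of $M$ if $M/\un xM$ has finite length. The systems of parameters are those with $s=d$. For a tuple $\un n=(n_1,\ldots,n_s)$ of positive integers put
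$$\un x(\un n)=(x_1^{n_1},\ldots,x_s^{n_s}),\qquad |\un n|=n_1+\cdots+n_s,$$
and write $\un x(n)$ when all the exponents equal $n$. This paper is about the behaviour in $\un n$ of the lengths $h_i(\un x(\un n);M)$ of the Koszul homology modules $H_i(\un x(\un n);M)$, and of Serre's partial Euler--Poincar\'e characteristics
$$\chi_k(\un x(\un n);M)=\sum_{i\geq k}(-1)^{i-k}h_i(\un x(\un n);M).$$

Garc\'ia Roig and Kirby \cite{GK} found that these functions need not be polynomials. For a system of parameters, two kinds of positive results are known. The first kind gives upper bounds. Following work of Garc\'ia Roig \cite{G}, N.~T.~Cuong and V.~T.~Khoi \cite{CK} showed that the least degree $p_k(M)$ of a polynomial majorizing $\chi_k(\un x(\un n);M)$ depends only on $M$ and $k$. The second kind concerns special systems of parameters. N.~T.~Cuong and D.~T.~Cuong \cite{CC} introduced dd-sequences and proved that for them $\chi_k(\un x(\un n);M)$ is an explicit polynomial of degree $p_k(M)$. This leaves a basic question: when $\un x$ is \emph{arbitrary}, does $\chi_k(\un x(\un n);M)$ have at least a leading term?

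The question is closely tied to Hilbert--Kunz theory. In characteristic $p$ the quotients $h_i(\un x(n);M)/n^d$ converge along the powers of $p$, by Monsky \cite{Mo} for $i=0$ and Seibert \cite{Sei} in general. They need not converge along all integers (Example \ref{ex}). In characteristic zero the limit for $i=0$ was considered by Brenner, Li and Miller \cite{BLM} as a naive analogue of the Hilbert--Kunz multiplicity. To our knowledge its existence has been established only in special cases.

We answer the question affirmatively for all local rings containing $\mathbb Q$. There are six sections. Section 2 contains the estimates for Koszul homology that we need. Section 3 treats local rings of algebraic varieties, and Section 4 passes to arbitrary local rings. Together they prove the main result of the paper.

\begin{theorem}\label{T1}
Assume that $R$ contains $\mathbb Q$, and let $\un x=(x_1,\ldots,x_s)$ be a multiplicity system of $M$. For every $i$ there is a continuous function $\Phi_i$ on $\mathbb R_{\geq0}^s$, homogeneous of degree $d$, such that
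$$h_i(\un x(\un n);M)=\Phi_i(\un n)+o(|\un n|^d)\qquad\text{as }\min_l n_l\to\infty.$$
In particular, the limit
$$\lim_{n\to\infty}\frac{\ell(M/(x_1^n,\ldots,x_s^n)M)}{n^d}$$
exists.
\end{theorem}

For a system of parameters and $k\geq 1$, the function $\chi_k$ grows more slowly than $|\un n|^d$, so a finer statement is needed. It is proved in Section 5. Let $D_j(M)$ be the Matlis dual of $H^j_\fm(M)$, a finitely generated module over the completion $\widehat R$. Recall that $\chi_k$ vanishes for $k>d-\depth M$.

\begin{theorem}\label{T2}
Assume that $R$ contains $\mathbb Q$. Let $\un x$ be any system of parameters of $M$, let $1\leq k\leq d-\depth M$, and put $\delta=\max_{j\leq d-k}\dim D_j(M)$. Then $\delta=p_k(M)$, and the following hold as $\min_l n_l\to\infty$.

(i) We have
$$\chi_k(\un x(\un n);M)=\sum_{j=0}^{d-k}\chi_{d-k-j+1}(\un x(\un n);D_j(M))+O(|\un n|^{\delta-1}).$$

(ii) There is a continuous function $\Psi_k$ on $\mathbb R^d_{\geq0}$, homogeneous of degree $\delta$ and strictly positive on $\mathbb R^d_{>0}$, such that
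$$\chi_k(\un x(\un n);M)=\Psi_k(\un n)+o(|\un n|^{\delta}).$$
\end{theorem}

\noindent
The equality $\delta=p_k(M)$ is a by-product. For $k=1$ it is due to N.~T.~Cuong \cite{C}.

In Section 6 we apply the method to line bundles. K\"uronya \cite{Ku} defined the asymptotic cohomological functions of a line bundle $L$ on a $d$-dimensional projective variety $X$ by
$$\widehat h^q(X,L)=\limsup_{n\to\infty}\frac{h^q(X,L^n)}{n^d/d!}.$$
For $q=0$ this is the volume, which is known to be a limit \cite[11.4.7]{La}. Whether the same holds for all $q$ was left open in \cite{Ku, FKL}, and we know of no later solution.

\begin{theorem}\label{T3}
Let $X$ be an integral projective scheme of dimension $d\geq 1$ over a field of characteristic zero, and $L$ a line bundle on $X$. Then $\widehat h^q(X,L)$ is a limit for every $q$. Moreover, there is a constant $C$ such that
$$h^q(X,L^n)\geq \widehat h^q(X,L)\,\frac{n^d}{d!}-Cn^{d-1}\qquad\text{for all }n\geq1.$$
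\end{theorem}

Our last result concerns the lengths of local cohomology modules of powers of an ideal. For polynomial rings, the case $i=0$ of the limit below was treated in \cite{CHST}. For $i>0$, Dao and Monta\~no \cite{DM} proved that the upper limit is finite, and obtained convergence for certain monomial ideals.

\begin{theorem}\label{T4}
Let $R$ be a standard graded domain of dimension $d$ over a field of characteristic zero, with irrelevant ideal $\fm$. Let $I\neq0$ be a homogeneous ideal. Then for all $i\geq1$ and $\alpha>0$ the following limit exists and is finite:
$$\lim_{n\to\infty}\frac{\ell\big(H^i_\fm(R/I^n)_{\geq-\alpha n}\big)}{n^d}.$$
\end{theorem}

The main idea is as follows. Fix $n$ and reduce modulo a large prime $p$. This does not change the length at the exponent $n$, and it can only increase the length at the exponent $pn$. In characteristic $p$ the second length is at most $p^d$ times the first, up to a controlled error. Since the ratio of consecutive primes tends to $1$, a single exponent $n$ thus bounds the upper limit over \emph{all} exponents.

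The Frobenius estimate is of the kind introduced by Monsky \cite{Mo} and made uniform by Tucker \cite{Tu} and Smirnov \cite{Sm}. Totaro \cite{To} combined Frobenius with semicontinuity to deduce asymptotic vanishing in characteristic zero from vanishing for one power of a line bundle. Our argument is a quantitative version of that idea, in which $p$ runs through all large primes. Formal power series cannot in general be reduced modulo $p$, so arbitrary local rings require a separate argument.

\section{Koszul homology with respect to powers}

In this section $G$ is a bounded complex of finitely generated modules over a Noetherian ring $R$. If $\un y=(y_1,\ldots,y_s)$ and $R/(\un y)$ has finite length, we put
$$K(\un y;G)=K(\un y;R)\otimes_RG,\quad h_i(\un y;G)=\ell(H_i(K(\un y;G))),\quad h(\un y;G)=\sum_ih_i(\un y;G).$$
These numbers do not change when $\un y$ is multiplied by an invertible matrix. We will often use the inclusion $(\un x)^{|\un n|}\subseteq(\un x(\un n))$.

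\begin{lemma}\label{basic}
(i) For an exact triangle $G'\to G\to G''$ we have
$$|h_i(\un y;G)-h_i(\un y;G')|\leq h(\un y;G''),\qquad h(\un y;G)\leq h(\un y;G')+h(\un y;G'').$$

(ii) If $\un y=(uv,\un y')$, then
$$|h_i(\un y;G)-h_i(u,\un y';G)|\leq h(v,\un y';G),\qquad h(\un y;G)\leq h(u,\un y';G)+h(v,\un y';G).$$

(iii) Let $\un t=(t_1,\ldots,t_r)$ with $R/(\un t)$ of finite length. If $t_j^{m_j}\in(\un y)$ for all $j$, then $h(\un y;G)\leq 2^sm_1\cdots m_r\,h(\un t;G)$.

(iv) If $R$ is local, $(\un x)$ is $\fm$-primary and all homology modules of $G$ have dimension at most $e$, then $h(\un x(\un n);G)=O(|\un n|^e)$.
\end{lemma}
\begin{proof}
Statement (i) follows from the long exact sequence, and (ii) from the triangle $K(u;R)\to K(uv;R)\to K(v;R)$.

In (iii), the complex $K(\un y,\un t(\un m);G)$ is isomorphic to $K(\un y,0,\ldots,0;G)$. Adjoining an element to a sequence at most doubles $h$. Hence
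$$h(\un y;G)\leq h(\un y,\un t(\un m);G)\leq2^sh(\un t(\un m);G),$$
and (ii) finishes the proof.

For (iv) we may assume by (i) that $G$ is a module. Apply (iii) over $R/\Ann G$, with a system of parameters $\un t$ in $(\un x)$ and $m_j=|\un n|$.
\end{proof}

For the next two lemmas, let $R$ be a local domain of dimension $d\geq1$ and let $(\un x)$ be $\fm$-primary. For each $l$ with $x_l\neq0$, fix a sequence $\un t^{(l)}$ in $(\un x)$ such that $(x_l,\un t^{(l)})$ is a system of parameters. For a finitely generated $R$-module $N$ put $\gamma(N)=2^s\sum_lh(x_l,\un t^{(l)};N)$, the sum being over these $l$. Lemma \ref{basic}(iii) gives
\begin{equation}\label{edge}
h(x_1^{n_1},\ldots,x_l^{j},\ldots,x_s^{n_s};N)\leq\gamma(N)\,j\,|\un n|^{d-1}\qquad(x_l\neq0,\ 1\leq j\leq n_l).
\end{equation}

\begin{lemma}\label{lip}
The function $f(\un n)=h_i(\un x(\un n);R)$ satisfies, for some constant $C$,
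\begin{equation}\label{Lip}
|f(\un n)-f(\un m)|\leq C\,|\un n-\un m|\,(1+|\un n|+|\un m|)^{d-1}.
\end{equation}
\end{lemma}
\begin{proof}
Here $|\cdot|$ is the sum of the absolute values of the coordinates. If $x_l=0$, then $f$ does not depend on $n_l$. Otherwise, raising $n_l$ by one changes $f$ by at most $\gamma(R)|\un n|^{d-1}$, by Lemma \ref{basic}(ii) and (\ref{edge}).
\end{proof}

\begin{lemma}\label{nil}
Let $T=R\oplus\fn$ be a module-finite $R$-algebra, where $\fn$ is an ideal with $\fn^j=0$. Let $x'_l\in T$ with $x'_l\equiv x_l \pmod{\fn}$. Let $G$ be a bounded complex of finitely generated $T$-modules, and $N=\bigoplus_{e,m}\fn^eG_m/\fn^{e+1}G_m$. If $\min_ln_l>j$, then
$$|h_i(\un x'(\un n);G)-h_i(\un x(\un n);G)|\leq2s\,\gamma(N)\,j\,|\un n|^{d-1}.$$
\end{lemma}
\begin{proof}
We replace ${x'_l}^{n_l}$ by $x_l^{n_l}$ for one $l$ at a time. If $x_l=0$, both elements are zero. Otherwise, by the binomial formula, each has the form $x_l^{n_l-j}q$ with $q\equiv x_l^j\pmod\fn$. By Lemma \ref{basic}(ii), deleting the factor $q$ changes $h_i$ by at most $h(\ldots,q,\ldots;G)$. Filter $G$ by degree and by the powers of $\fn$. Lemma \ref{basic}(i) then bounds this number by the left side of (\ref{edge}).
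\end{proof}

The inequality (\ref{Lip}) lets us work with a single exponent.

\begin{lemma}\label{extend}
Let $\Gamma$ be $\mathbb Z_{>0}^s$ or $\mathbb Z^s$, and let $f:\Gamma\to\mathbb R$ satisfy (\ref{Lip}) with $d\geq1$.

(i) Let $\un a\in\Gamma$, and let $N_1<N_2<\cdots$ be positive integers with $N_{j+1}/N_j\to1$. Then $f(n\un a)/n^d$ has the same upper and lower limits along $(N_j)$ as along all $n$.

(ii) Suppose that $f(n\un a)/n^d$ converges for every $\un a\in\Gamma$. Then $f(\un n)=\Phi(\un n)+o(|\un n|^d)$ as $|\un n|\to\infty$, where $\Phi$ is continuous and homogeneous of degree $d$ on the closed cone spanned by $\Gamma$.
\end{lemma}
\begin{proof}
Statement (i) is immediate from (\ref{Lip}). In (ii), the limit $\Phi(\un a)$ is homogeneous, so it extends to rational points. It is Lipschitz on bounded sets by (\ref{Lip}), so it extends to the closed cone. Given $\varepsilon>0$, choose finitely many $\un a\in\Gamma$, all of the same norm $b$, such that the points $\un a/b$ are $\varepsilon$-dense among the points of norm one in the cone. Compare $\un n$ with the nearest of the points $\lfloor|\un n|/b\rfloor\,\un a$. This gives $\limsup|f(\un n)-\Phi(\un n)|/|\un n|^d=O(\varepsilon)$.
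\end{proof}

\begin{definition}
Let $R$ be a local domain of dimension $d\geq1$. A sequence $\un x$ generating an $\fm$-primary ideal is \emph{convergent} if $h_i(\un x(n);R)/n^d$ converges for all $i$. The ring $R$ is \emph{convergent} if all such sequences are.
\end{definition}

Since $h_i(0,\un y;R)=h_i(\un y;R)+h_{i-1}(\un y;R)$, it suffices to test sequences of nonzero elements. If $R$ is convergent, then Theorem \ref{T1} holds for $M=R$: apply the definition to the sequences $\un x(\un a)$, and use Lemmas \ref{lip} and \ref{extend}. The following associativity formula reduces modules and complexes to domains.

\begin{proposition}\label{assoc}
Let $R$ be a complete local ring of dimension $d$ containing $\mathbb Q$, and let $(\un x)$ be $\fm$-primary. For $\min_ln_l\gg0$ we have
$$h_i(\un x(\un n);G)=\sum_{\dim R/\fp=d}\ \sum_j\ell(H_j(G)_\fp)\,h_{i-j}(\un x(\un n);R/\fp)+O(|\un n|^{d-1}).$$
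\end{proposition}
\begin{proof}
If $d=0$, then $\un x(\un n)=0$ for large exponents and the formula is exact. Let $d\geq1$. By Lemma \ref{basic}(i) and (iv), a map of complexes whose cone has homology of dimension less than $d$ changes $h_i$ only by $O(|\un n|^{d-1})$.

Choose a power series subring $A$ over which $R$ is finite, and let $Q$ be its fraction field. Then $R\otimes_AQ=\prod R_\fp$, where $\fp$ runs over the primes in the statement. The residue field of $R_\fp$ is separable over $Q$, so it lifts to a subfield of $R_\fp$ containing $Q$. Let $T_\fp\subseteq R_\fp$ be the subring generated by the image of $R$ and the lift of $R/\fp$. It is finite over $A$, and $T_\fp=R/\fp\oplus\fn$ with $\fn$ nilpotent.

The map $G\to\bigoplus_\fp G\otimes_RT_\fp$ becomes an isomorphism over $Q$, so we may treat each $G\otimes_RT_\fp$ separately. By Lemma \ref{nil} we may replace $\un x$ by its residue in $R/\fp\subseteq T_\fp$. As a complex over the domain $R/\fp$, the complex $G\otimes_RT_\fp$ has $j$-th homology of rank $\lambda_j=\ell(H_j(G)_\fp)$. Choosing cycles that give bases over the fraction field, we obtain a map $\bigoplus_j(R/\fp)^{\lambda_j}[j]\to G\otimes_RT_\fp$ whose cone has torsion homology. The formula follows.
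\end{proof}

\section{Reduction to positive characteristic}

We begin with a standard fact on discriminants; compare \cite[Lemma 6.5]{HH}. What matters here is that the element $c$ is defined without reference to $p$.

\begin{lemma}\label{disc}
Let $A=\kappa[z_1,\ldots,z_d]$, where $\kappa$ is a perfect field of characteristic $p$, and let $Q$ be the fraction field of $A$. Let $B$ be a finite $A$-algebra, torsion-free over $A$. Suppose that $e_1,\ldots,e_r\in B$ form a basis of $B\otimes_AQ$ with $c=\det(\Tr(e_ie_j))\neq0$. Then $B$ is reduced and
$$c^pB\ \subseteq\bigoplus_{0\leq\alpha_1,\ldots,\alpha_d<p}z^\alpha B^p\ \subseteq\ B,$$
where $B^p$ is the subring of $p$-th powers.
\end{lemma}
\begin{proof}
The $Q$-algebra $B_Q=B\otimes_AQ$ is \'etale because $c\neq0$. So it is reduced, and $Q\otimes_{Q^p}B_Q^p\to B_Q$ is an isomorphism. Hence the sum is direct and the $e_i^p$ form a basis of $B_Q$. This basis has discriminant $c^p$. Elements of $B$ have traces in the normal domain $A$, so Cramer's rule gives $c^pB\subseteq\sum Ae_i^p$. Finally $A=\bigoplus z^\alpha A^p$.
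\end{proof}

Let $\Bbbk$ be a field of characteristic zero and $\Lambda\subseteq\Bbbk$ a finitely generated $\mathbb Z$-subalgebra. By a \emph{point} of $\Lambda$ we mean the residue field $\kappa$ of a maximal ideal. It is a finite field. We use three facts.

\medskip\noindent
(a) If $0\neq g\in\Lambda$, then for every sufficiently large prime $p$ there is a point of characteristic $p$ at which $g$ does not vanish. This follows from Chevalley's theorem on constructible images.

\medskip\noindent
(b) Let $G$ be a bounded complex of flat $\Lambda$-modules with finitely generated homology. Then $\dim_\Bbbk H_i(G\otimes\Bbbk)\leq\dim_\kappa H_i(G\otimes\kappa)$ at every point. Equality holds outside the zero set of some $g\neq0$. See \cite[\S5]{Mu}.

\medskip\noindent
(c) Let $B$ be a domain finite over a polynomial subring $A$ over $\Bbbk$. Let $e_1,\ldots,e_r\in B$ be a basis of the extension of fraction fields, and let $c\neq0$ be its discriminant. For $\Lambda$ large enough these data have $\Lambda$-flat models that satisfy the hypotheses of Lemma \ref{disc} at every point. Indeed, choose $0\neq a\in A$ with $aB\subseteq\bigoplus Ae_i$. By generic freeness we may assume that the cokernel of the injection $a:B_\Lambda\to\bigoplus A_\Lambda e_i$ is $\Lambda$-flat. Then the injection persists at every point. The trace commutes with specialization because $B_\Lambda[1/a]$ is free on the $e_i$. It remains to invert a coefficient of $ac$.

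\begin{proposition}\label{alg}
Let $R=B_\fm$, where $B$ is a finitely generated domain over $\Bbbk$ of dimension $d\geq1$ and $B/\fm=\Bbbk$. Let $\un x$ generate an $\fm R$-primary ideal, and put $f(n)=h_i(\un x(n);R)$. There is a constant $C$ such that
\begin{equation}\label{fekete}
\limsup_{N\to\infty}\frac{f(N)}{N^d}\leq\frac{f(n)}{n^d}+\frac Cn\qquad\text{for all }n\geq1.
\end{equation}
In particular $R$ is convergent.
\end{proposition}
\begin{proof}
We may assume that the $x_l$ lie in $B$. Choose a Noether normalization $A\subseteq B$ and $e_1,\ldots,e_r,c$ as in (c). After multiplying $e_1$ by a nonzero element of $A\cap\fm$, we have $c\in\fm$. Choose $\un t=(t_2,\ldots,t_d)$ in $\un xB$ such that $(c,\un t)$ is a system of parameters of $R$. Then choose $b\notin\fm$ such that both $(\un x)$ and $(c,\un t)$ are $\fm B'$-primary in $B'=B[1/b]$.

Fix $\Lambda$ as in (c). Take it so large that $B'_\Lambda/(\un x)$ and $B'_\Lambda/(c,\un t)$ are finite over $\Lambda$, and that the $t_j$ lie in $\un xB_\Lambda$. Over a point $\kappa$ we measure modules by their $\kappa$-dimension; Lemma \ref{basic}(i)--(iii) holds for this measure with the same proof. By (b) we may also assume that $h(c,\un t;B'_\kappa)$ has the same value $h_*$ at all points. None of these choices depends on $n$.

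Put $f_\kappa(n)=h_i(\un x(n);B'_\kappa)$. The complexes $K(\un x(n);B'_\Lambda)$ satisfy the hypotheses of (b), so $f(n)\leq f_\kappa(n)$ for all $n$ and $\kappa$.

Let $\kappa$ be a point of characteristic $p$. Let $F_*B'_\kappa$ be $B'_\kappa$, regarded as a module over itself through the Frobenius map. By Lemma \ref{disc} and localization, multiplication by $c$ on $F_*B'_\kappa$ factors through a free module of rank $p^d$. The module
$$H=H_i(\un x(n);F_*B'_\kappa)=F_*H_i(\un x(pn);B'_\kappa)$$
has dimension $f_\kappa(pn)$, since $\kappa$ is perfect. The factorization gives $\dim cH\leq p^df_\kappa(n)$. On the other hand $H/cH$ embeds in $H_i(\un x(n),c;F_*B'_\kappa)$. Since $t_j^{spn}\in(\un x(pn))$, Lemma \ref{basic}(iii) gives
$$\dim H/cH\leq h(\un x(pn),c^p;B'_\kappa)\leq2^{s+1}p\,(spn)^{d-1}h_*.$$
With $C=2^{s+1}s^{d-1}h_*$ we obtain
$$f(pn)\leq f_\kappa(pn)\leq p^df_\kappa(n)+Cp^dn^{d-1}.$$

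Now fix $n$. By (a) and (b), for every large prime $p$ there is a point $\kappa$ of characteristic $p$ with $f_\kappa(n)=f(n)$. Hence
$$\frac{f(pn)}{(pn)^d}\leq\frac{f(n)}{n^d}+\frac Cn\qquad\text{for all large primes }p.$$
By the prime number theorem, the ratio of consecutive primes tends to $1$. So (\ref{fekete}) follows from Lemmas \ref{lip} and \ref{extend}(i). Taking the lower limit over $n$ in (\ref{fekete}) shows that $f(n)/n^d$ converges.
\end{proof}

\section{Complete local rings}

We now show that convergence passes to completions and to hypersurface sections, and that these two operations reach every complete local domain containing $\mathbb Q$. The first lemma is an elementary counterpart of the $\fm$-adic continuity of Hilbert--Kunz multiplicity studied in \cite{PS}.

\begin{lemma}\label{perturb}
Let $R$ be a local domain of dimension $d\geq1$, and let $\un x$ be a sequence of nonzero elements generating an $\fm$-primary ideal. There is a constant $C$ such that, for all large $r$ and all $\un x'\equiv\un x\pmod{\fm^r}$,
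$$\limsup_{n\to\infty}\frac{|h_i(\un x'(n);R)-h_i(\un x(n);R)|}{n^d}\leq\frac Cr.$$
Consequently, if $R$ is convergent and $\widehat R$ is a domain, then $\widehat R$ is convergent.
\end{lemma}
\begin{proof}
Choose $a$ such that $\fm^a$ lies in $(\un x)$ and in each of the ideals $(x_l,\un t^{(l)})$ of Section 2. Let $r>as$. By Nakayama's lemma $(\un x')=(\un x)$, so $\fm^{asn}\subseteq(\un x'(n))$. For large $n$ put $j=\lfloor asn/r\rfloor$, so that $1\leq j<n$. Set $g_l=x'_l-x_l$ and
$$q_l=\sum_{e=0}^j\binom nex_l^{j-e}g_l^e,\qquad y_l=x_l^{n-j}q_l.$$
Then ${x'_l}^n-y_l\in\fm^{r(j+1)}\subseteq\fm\cdot(\un x'(n))$. So $\un y$ and $\un x'(n)$ differ by an invertible matrix, and they have the same Koszul homology.

Modulo $(\un t^{(l)})$ we have $g_l\in\fm x_l$, so $q_l$ is congruent to a unit times $x_l^j$. Therefore
$$h(q_l,\un t^{(l)};R)=h(x_l^j,\un t^{(l)};R)\leq j\,h(x_l,\un t^{(l)};R).$$
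Now delete the factors $q_l$ from $\un y$ one at a time. By Lemma \ref{basic}(ii), each step changes $h_i$ by at most $h(\un w;R)$, where $\un w$ is a sequence of length $s$ whose ideal contains $q_l$ and $\fm^{asn}$. By Lemma \ref{basic}(iii) this is at most $2^s(asn)^{d-1}j\,h(x_l,\un t^{(l)};R)$. We arrive at $\un x(n-j)$, which we compare with $\un x(n)$ by Lemma \ref{lip}. The total error is $O(jn^{d-1})$, with a constant independent of $r$ and $\un x'$. This proves the inequality.

For the last assertion, apply the inequality to $\widehat R$, with $\un x'$ chosen in $R$.
\end{proof}

\begin{lemma}\label{section}
Let $\cR$ be a complete local domain containing $\mathbb Q$, and let $0\neq v\in\cR$ be such that $R=\cR/v\cR$ is a domain of dimension $d\geq1$. If $\cR$ is convergent, then so is $R$.
\end{lemma}
\begin{proof}
Choose a subring $A=\Bbbk[[v,z_1,\ldots,z_d]]$ over which $\cR$ is finite. Since $v\cR$ is prime and the characteristic is zero, $\cR\otimes_AA_{(v)}$ is \'etale over $A_{(v)}$. Thus $\partial/\partial v$ extends to a derivation $\partial$ of this ring. There is $c\in A\setminus vA$ with $c\,\partial(\cR)\subseteq\cR$. By induction, $c^{2e}\partial^e(\cR)\subseteq\cR$ for all $e$.

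Let $j\geq1$ and $T=R[W]/(W^j)$, and denote residues in $R$ by a bar. By the Leibniz rule, the formula
$$\tau(a)=\sum_{e<j}\frac{\overline{c^{2e}\partial^ea}}{e!}\,W^e$$
defines a ring homomorphism $\cR\to T$, and $\tau(v)=\bar c^{\,2}W$. Consider the induced map $\cR/v^j\cR\to T$, and filter the two sides by the powers of $v$ and of $W$. On the $e$-th graded pieces the map is multiplication by $\bar c^{\,2e}$ on $R$. So it is injective, and its cokernel has a filtration by at most $j^2$ copies of $R/\bar cR$.

Let $\un x$ be a sequence in $R$ generating an ideal primary to the maximal ideal, and let $\un y$ be a lift to $\cR$. For $1\leq j<n$ we get, with constants independent of $j$ and $n$,
\begin{align*}
h_i(\un y(n),v^j;\cR)&=h_i(\un y(n);\cR/v^j\cR)\\
&=h_i(\tau(\un y)(n);T)+O(j^2n^{d-1})\\
&=j\,h_i(\un x(n);R)+O(j^2n^{d-1}).
\end{align*}
The second equality follows from Lemma \ref{basic}(i) and (iv). The third follows from Lemma \ref{nil}, with $\fn=WT$ and $N=R^j$.

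Fix $a\geq2$, put $n=aj$ and divide by $jn^d$. The left side converges as $j\to\infty$, because $(\un y(a),v)$ is convergent on $\cR$, which has dimension $d+1$. So the upper and lower limits of $h_i(\un x(n);R)/n^d$ along the multiples of $a$ differ by $O(1/a)$. By Lemma \ref{extend}(i), these are the upper and lower limits along all $n$. Since $a$ is arbitrary, they coincide.
\end{proof}

We use Popescu's theorem \cite{Po} in the following form: $\Bbbk[[X_1,\ldots,X_e]]$ is a filtered colimit of smooth $\Bbbk[X_1,\ldots,X_e]$-algebras.

\begin{lemma}\label{algebraize}
Let $R$ be a complete local domain with coefficient field $\Bbbk$ of characteristic zero. Then $R\cong\widehat\cR/(v_1,\ldots,v_m)$, where $\cR$ is a local ring as in Proposition \ref{alg} or a field, $v_1,\ldots,v_m$ is a regular sequence of $\widehat\cR$, and each $\widehat\cR/(v_1,\ldots,v_l)$, $0\leq l\leq m$, is a domain.
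\end{lemma}
\begin{proof}
Write $R$ as a quotient of $S=\Bbbk[[X_1,\ldots,X_e]]$, and take a finite free resolution $F$ of $R$ over $S$ with $F_0=S$. By Popescu's theorem there are a smooth $\Bbbk[X_1,\ldots,X_e]$-algebra $P$, a map $P\to S$, and a complex $G$ of free $P$-modules with $G\otimes_PS=F$. Localize $P$ at the preimage of the maximal ideal of $S$. Its residue field is then $\Bbbk$, and $\widehat P\to S$ is a surjection of regular local rings. The kernel is generated by a regular sequence $v_1,\ldots,v_m$.

Let $G'$ be a finite free complex over a local ring, and let $v$ be a nonzerodivisor in the maximal ideal such that $G'/vG'$ is acyclic. The long exact sequence and Nakayama's lemma show that $G'$ is acyclic and that $v$ is regular on $H_0(G')$. Apply this $m$ times, and put $\cR=H_0(G)$, a quotient ring of $P$. We find that $v_1,\ldots,v_m$ is regular on $\widehat\cR$, with quotient $R$. Finally, a local ring is a domain if its quotient by a regular element is a domain. So all the intermediate quotients, and $\cR$ itself, are domains.
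\end{proof}

\noindent
{\it Proof of Theorem \ref{T1}.}
We may replace $M$ by $\widehat M$ and $R$ by $\widehat R/\Ann\widehat M$. If $d=0$, the function is eventually constant. If $d\geq1$, Proposition \ref{assoc} reduces the theorem to the case where $M=R$ is a complete domain. Write $R$ as in Lemma \ref{algebraize}. The ring $\cR$ is convergent by Proposition \ref{alg}, and $\widehat\cR$ is convergent by Lemma \ref{perturb}. Applying Lemma \ref{section} $m$ times, we see that $R$ is convergent. The theorem now follows from Lemmas \ref{lip} and \ref{extend}(ii). \qed

\section{Partial Euler--Poincar\'e characteristics}

We need two lemmas for Theorem \ref{T2}. The first is well known.

\begin{lemma}\label{torsion}
Let $G$ be a bounded cochain complex of finitely generated modules over a Noetherian ring, with cohomology killed by an ideal $J$. Then $G$ has a quasi-isomorphic quotient complex killed by a power of $J$.
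\end{lemma}
\begin{proof}
Let $\partial$ be the differential and $Z^m$ the module of cocycles. By the Artin--Rees lemma we can choose integers $N_m$, increasing with $m$, such that
$$J^{N_m}G^m\cap Z^m\subseteq J^{N_{m-1}+1}Z^m\subseteq\partial(J^{N_{m-1}}G^{m-1}).$$
The modules $J^{N_m}G^m+\partial(J^{N_{m-1}}G^{m-1})$ then form an exact subcomplex. Take the quotient by it.
\end{proof}

The second lemma is a lower bound. Its proof exchanges parameters one at a time, the usual device for showing that invariants such as $p_k(M)$ are well defined; compare \cite{CK}. We use Serre's theorem \cite[Appendice II]{Se}: for a multiplicity system $\un y$ of $N$ and $k\geq1$, we have $\chi_k(\un y;N)\geq0$, with equality only if $H_i(\un y;N)=0$ for all $i\geq k$.

\begin{lemma}\label{lower}
Let $S$ be a regular local ring of dimension $d$ with a system of parameters $\un x$, let $N$ be a finitely generated $S$-module, and let $k\geq1$. Suppose that $\fp$ is a prime with $\dim S/\fp=\delta$ such that $N_\fp$ has projective dimension at least $k$. Then $\chi_k(\un x(\un n);N)$ is nondecreasing in each $n_l$, and there is an integer $a$ such that $\chi_k(\un x(an);N)\geq n^\delta$ for all $n$.
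\end{lemma}
\begin{proof}
For a system of parameters $(\un z,u)$ of $S$, the long exact sequence of Koszul homology gives
\begin{equation}\label{AB}
\chi_k(\un z,u;N)=\ell(0:_{H_{k-1}(\un z;N)}u)+\sum_\fq\chi_k(\un z;N_\fq)\,\ell(S/(\fq,u)),
\end{equation}
where $\fq$ runs over the minimal primes of $(\un z)$. All terms are nonnegative. So $\chi_k$ does not decrease when one parameter is replaced by a multiple which is still a parameter. This proves the first assertion.

Choose a system of parameters $\un y$ with $y_1,\ldots,y_{d-\delta}\in\fp$. Choose primes $\fp=\fq_{d-\delta}\subset\cdots\subset\fq_d$ with $\fq_l$ minimal over $(\fq_{l-1},y_l)$. By Serre's theorem and the depth sensitivity of the Koszul complex, $\chi_k(y_1^n,\ldots,y_{d-\delta}^n;N_\fp)\geq1$. Formula (\ref{AB}) over $S_{\fq_l}$ gives
$$\chi_k(y_1^n,\ldots,y_l^n;N_{\fq_l})\geq n\,\chi_k(y_1^n,\ldots,y_{l-1}^n;N_{\fq_{l-1}}).$$
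Hence $\chi_k(\un y(n);N)\geq n^\delta$.

By prime avoidance and induction on $d$, the systems $\un y$ and $\un x$ are joined by a chain of systems of parameters in which neighbours differ in one entry. Let $(\un z,u)$ and $(\un z,w)$ be neighbours. There is $a$ with $w^a\in(\un z,u)^d$. Then $w^{an}\in(\un z(n),u^n)$, so $w^{an}$ is a multiple of $u^n$ modulo $(\un z(n))$. Therefore
$$\chi_k(\un z(an),w^{an};N)\geq\chi_k(\un z(n),w^{an};N)\geq\chi_k(\un z(n),u^n;N).$$
Applying this along the chain proves the lemma.
\end{proof}

\noindent
{\it Proof of Theorem \ref{T2}.}
We may assume that $R$ is complete and $M$ is faithful. Then $R$ is finite over the power series ring $S=\Bbbk[[x_1,\ldots,x_d]]$, where $\Bbbk$ is a coefficient field. Let $F$ be a finite free resolution of $M$ over $S$, and put $F^*=\Hom_S(F,S)$. By local duality, its cohomology modules are
$$E^j=\Ext^j_S(M,S)\cong D_{d-j}(M).$$

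The ring $\bar S=S/(\un x(\un n))$ is Artinian and Gorenstein, so
$$h_i(\un x(\un n);M)=\ell(H_i(F\otimes\bar S))=\ell(H^i(F^*\otimes\bar S)).$$
Let $G=\tau^{\geq k}F^*$ be the canonical truncation. The Koszul complex of $\tau^{<k}F^*$ has cohomology only in degrees less than $k$. Hence
\begin{equation}\label{trunc}
h_i(\un x(\un n);M)=\ell\big(H^i(K(\un x(\un n);G))\big)\qquad\text{for }i\geq k.
\end{equation}
The cohomology modules of $G$ are the $E^j$ with $j\geq k$, and their largest dimension is $\delta$. By Lemma \ref{torsion} we may regard $G$ as a complex over a quotient ring of $S$ of dimension $\delta$. Apply Proposition \ref{assoc} over this ring, both to $G$ and to each $E^j$. Comparing the results, we get
$$h_i(\un x(\un n);M)=\sum_{j\geq k}h_{j-i}(\un x(\un n);E^j)+O(|\un n|^{\delta-1})\qquad(i\geq k).$$
For $j\geq1$ we have $\dim E^j<d$, and so $\chi_0(\un x(\un n);E^j)=0$. It follows that
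$$\sum_{i=k}^j(-1)^{i-k}h_{j-i}(\un x(\un n);E^j)=\chi_{j-k+1}(\un x(\un n);E^j).$$
This proves (i).

Now apply Theorem \ref{T1} to those $E^j$, $j\geq k$, that have dimension $\delta$, and Lemma \ref{basic}(iv) to the others. This gives a continuous homogeneous function $\Psi_k$ satisfying the asymptotic formula in (ii).

Choose $j\geq k$ and a prime $\fp$ in the support of $E^j$ with $\dim S/\fp=\delta$. Then $M_\fp$ has projective dimension at least $k$. By Lemma \ref{lower}, $\Psi_k(\un b)\geq(\min_lb_l/a)^\delta>0$ for all $\un b\in\mathbb R^d_{>0}$, and $p_k(M)\geq\delta$. Conversely, (\ref{trunc}) and Lemma \ref{basic}(iv) give $\chi_k(\un x(\un n);M)=O(|\un n|^\delta)$ for all $\un n$. Thus $p_k(M)=\delta$. \qed

\begin{remark}
If $\un x$ is a dd-sequence, the formula of \cite[Theorem 1.3]{CC} shows that $\Psi_k(\un n)$ is a constant multiple of $n_1\cdots n_\delta$. If $k=1$ and $\delta=0$, Theorem \ref{T2}(i) is the classical formula
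$\chi_1(\un x(\un n);M)=\sum_{j<d}\binom{d-1}j\ell(H^j_\fm(M))$
for generalized Cohen--Macaulay modules and large exponents.
\end{remark}

The next example shows that $\Psi_k$ need not be a polynomial, and that both theorems fail in every positive characteristic.

\begin{example}\label{ex}
Let $S=\Bbbk[[x_1,x_2,x_3]]$ and $M=S\oplus S/(x_1+x_2-x_3)$. Then $p_1(M)=2$ and
$$\chi_1(\un x(\un n);M)=\ell\big(\Bbbk[x,y]/(x^{n_1},y^{n_2},(x+y)^{n_3})\big).$$

Let $\Bbbk$ have characteristic zero. By the Clebsch--Gordan rule, $x+y$ acts on $\Bbbk[x,y]/(x^{n_1},y^{n_2})$ with Jordan blocks of sizes $n_1+n_2+1-2j$ for $1\leq j\leq\min(n_1,n_2)$. Hence $\Psi_1(\un n)=n_1n_2$ for $n_3\geq n_1+n_2$, while
$$\Psi_1(\un n)=n_1n_2-\tfrac14(n_1+n_2-n_3)^2\qquad\text{for }|n_1-n_2|\leq n_3\leq n_1+n_2.$$

Let $\Bbbk$ have characteristic $p$, and put $f(n)=\chi_1(\un x(n);M)/n^2$. Then $f(pn)=f(n)$ by the flatness of the Frobenius map. We have $f(1)=1$. But $f(p+1)<1$, since $(x+y)^{p+1}\notin(x^{p+1},y^{p+1})$. So $f(n)$ has no limit.
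\end{example}

\section{Line bundles and local cohomology modules}

Let $\Bbbk$ be a field of characteristic zero. For line bundles $L_1,\ldots,L_s$ and $\un n\in\mathbb Z^s$ write $L^{\un n}=L_1^{n_1}\otimes\cdots\otimes L_s^{n_s}$. The following standard estimate (compare \cite{Ku}) is needed uniformly over all points of $\Lambda$.

\begin{lemma}\label{unif}
Let $Z$ be a projective $\Bbbk$-scheme of dimension $e$ with line bundles $L_1,\ldots,L_s$. For $\Lambda$ large enough, there are flat models over $\Lambda$ and a constant $C$ with the following property. Over $\Bbbk$ and over every point of $\Lambda$, and for every $q$, the function $f(\un n)=h^q(Z,L^{\un n})$ is at most $C(1+|\un n|)^e$. If $e\geq1$, it also satisfies (\ref{Lip}) with $d=e$.
\end{lemma}
\begin{proof}
The case $e=0$ is clear. For $e\geq1$, write $L_l=\cO(D_l-D'_l)$ with effective Cartier divisors $D_l$ and $D'_l$. After enlarging $\Lambda$, these remain effective Cartier divisors in every fibre. Both $L^{\un n}$ and $L^{\un n}\otimes L_l$ embed in $L^{\un n}(D_l)$. The cokernels are the restrictions of $L^{\un n}(D_l)$ to $D_l$ and to $D'_l$. Add $\cO(D_l)$ to the list of line bundles and use induction on $e$. We find that changing $n_l$ by one changes $f$ by $O((1+|\un n|)^{e-1})$, uniformly over all points. Both assertions follow, because $f(0)$ is bounded independently of the point.
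\end{proof}

\noindent
{\it Proof of Theorem \ref{T3}.}
Let $B$ be the homogeneous coordinate ring of a projective embedding of $X$. It is finite over a polynomial subring $A=\Bbbk[z_0,\ldots,z_d]$ generated by linear forms. Choose a basis $e_1,\ldots,e_r$ of the extension of fraction fields consisting of homogeneous elements of $B$. Its discriminant $c$ is homogeneous, and defines an effective Cartier divisor $D$ on $X$.

Choose $\Lambda$ and graded models as in fact (c) of Section 3. Take $\Lambda$ so large that Lemma \ref{unif} applies to $X$ and to $D$, with the line bundles $L$ and $\cO(1)$. Below, $C_1,C_2,\ldots$ are constants independent of $n$ and of the point.

Let $\kappa$ be a point of characteristic $p$, and let $F$ be the absolute Frobenius morphism of $X_\kappa$. In the inclusions of Lemma \ref{disc}, take the parts of degree divisible by $p$ and pass to sheaves. We obtain
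$$F_*\cO(-pD)\subseteq\mathcal E\subseteq F_*\cO,\qquad\mathcal E=\bigoplus_\alpha\cO(-|\alpha|/p).$$
Here $\alpha$ runs over the elements of $\{0,\ldots,p-1\}^{d+1}$ with $|\alpha|$ divisible by $p$. There are $p^d$ of them, and $0\leq|\alpha|/p\leq d$.

Tensor with $L^n$ and use $F^*L^n=L^{pn}$. The image of the map
$$H^q(X_\kappa,L^{pn}(-pD))\longrightarrow H^q(X_\kappa,L^{pn})$$
has dimension at most $h^q(X_\kappa,\mathcal E\otimes L^n)$. By Lemma \ref{unif},
$$h^q(X_\kappa,\mathcal E\otimes L^n)\leq p^d\big(h^q(X_\kappa,L^n)+C_1n^{d-1}\big).$$
The cokernel of the map has dimension at most
$$h^q(pD_\kappa,L^{pn})\leq\sum_{j=0}^{p-1}h^q(D_\kappa,L^{pn}(-jD))\leq C_2\,p\,(pn)^{d-1}.$$

Now fix $n$. By facts (a) and (b), applied to \v Cech complexes, for every large prime $p$ there is a point $\kappa$ of characteristic $p$ with $h^q(X_\kappa,L^n)=h^q(X,L^n)$. Moreover $h^q(X,L^{pn})\leq h^q(X_\kappa,L^{pn})$. Therefore
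$$\frac{h^q(X,L^{pn})}{(pn)^d}\leq\frac{h^q(X,L^n)}{n^d}+\frac{C_1+C_2}n\qquad\text{for all large primes }p.$$
By the prime number theorem and Lemmas \ref{unif} and \ref{extend}(i), the upper limit of the left side over $p$ is $\widehat h^q(X,L)/d!$. This proves the inequality in the theorem. That inequality shows that the lower limit equals the upper limit. \qed

\medskip
\noindent
{\it Proof of Theorem \ref{T4}.}
Since $\dim R/I^n<d$, we may assume that $1\leq i\leq d-1$ and that $I$ is a proper ideal. Let $\pi:X\to\Proj R$ be the blow-up of the sheaf $\widetilde I$. Let $E$ be the exceptional divisor and $H$ the pullback of the hyperplane class. Then $\dim X=d-1$, and $\mathbf R\pi_*\cO(-nE)=\widetilde I^{\,n}$ for large $n$. So for large $n$ and all $j$,
$$H^{i+1}_\fm(I^n)_j=H^i(X,\cO(jH-nE)).$$
Choose an integer $\beta>0$ such that $\beta H-E$ is ample. By Fujita's vanishing theorem \cite[1.4.35]{La}, these groups vanish for $j\geq\beta n$ when $n$ is large.

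By Theorem \ref{T3} and Lemmas \ref{unif} and \ref{extend}(ii), there is a continuous function $\Theta$, homogeneous of degree $d-1$, such that
$$h^i(X,\cO(jH-nE))=\Theta(j,n)+o((|j|+n)^{d-1}).$$
Summing over $j$ gives a Riemann sum, so
$$\lim_{n\to\infty}\frac{\ell(H^{i+1}_\fm(I^n)_{\geq-\alpha n})}{n^d}=\int_{-\alpha}^\beta\Theta(u,1)\,du.$$

The graded dual of $H^e_\fm(R)$ is finitely generated of dimension at most $e$. Hence $\ell(H^e_\fm(R)_{\geq-\alpha n})/n^d$ tends to zero for $e<d$, and to a finite limit for $e=d$. The theorem now follows from the exact sequence
$$H^i_\fm(R)\to H^i_\fm(R/I^n)\to H^{i+1}_\fm(I^n)\to H^{i+1}_\fm(R),$$
whose last map is surjective when $i=d-1$. \qed

\begin{remark}
The inequalities in Proposition \ref{alg} and Theorem \ref{T3} bound the error term on one side only. We do not know whether it is always $O(n^{d-1})$. Also, the limit in Theorem \ref{T1} depends on the sequence $\un x$, and not only on the ideal it generates. It should be distinguished from the limit, as $p\to\infty$, of the Hilbert--Kunz multiplicities of the reductions modulo $p$. For the sequence $x,y,x+y$ of Example \ref{ex} the first limit is $3/4$ and the second is $1$. We make no claim about the existence of the second limit in general.
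\end{remark}

\begin{thebibliography}{99}

\bibitem{BLM} H. Brenner, J. Li and C. Miller, A direct limit for limit Hilbert--Kunz multiplicity for smooth projective curves, \emph{J. Algebra} \textbf{372} (2012), 488--504.

\bibitem{C} N. T. Cuong, On the dimension of the non-Cohen--Macaulay locus of local rings admitting dualizing complexes, \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{109} (1991), 479--488.

\bibitem{CC} N. T. Cuong and D. T. Cuong, dd-sequences and partial Euler--Poincar\'e characteristics of Koszul complex, \emph{J. Algebra Appl.} \textbf{6} (2007), 207--231.

\bibitem{CK} N. T. Cuong and V. T. Khoi, On the partial Euler--Poincar\'e characteristics of certain systems of parameters in local rings, \emph{Math. Z.} \textbf{222} (1996), 383--390.

\bibitem{CHST} S. D. Cutkosky, H. T. H\`a, H. Srinivasan and E. Theodorescu, Asymptotic behavior of the length of local cohomology, \emph{Canad. J. Math.} \textbf{57} (2005), 1178--1192.

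\bibitem{DM} H. Dao and J. Monta\~no, Length of local cohomology of powers of ideals, \emph{Trans. Amer. Math. Soc.} \textbf{371} (2019), 3483--3503.

\bibitem{FKL} T. de Fernex, A. K\"uronya and R. Lazarsfeld, Higher cohomology of divisors on a projective variety, \emph{Math. Ann.} \textbf{337} (2007), 443--455.

\bibitem{G} J.-L. Garc\'ia Roig, On polynomial bounds for the Koszul homology of certain multiplicity systems, \emph{J. London Math. Soc.} \textbf{34} (1986), 411--416.

\bibitem{GK} J.-L. Garc\'ia Roig and D. Kirby, On the Koszul homology modules for the powers of a multiplicity system, \emph{Mathematika} \textbf{33} (1986), 96--101.

\bibitem{HH} M. Hochster and C. Huneke, Tight closure, invariant theory, and the Brian\c con--Skoda theorem, \emph{J. Amer. Math. Soc.} \textbf{3} (1990), 31--116.

\bibitem{Ku} A. K\"uronya, Asymptotic cohomological functions on projective varieties, \emph{Amer. J. Math.} \textbf{128} (2006), 1475--1519.

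\bibitem{La} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I, II}, Springer, 2004.

\bibitem{Mo} P. Monsky, The Hilbert--Kunz function, \emph{Math. Ann.} \textbf{263} (1983), 43--49.

\bibitem{Mu} D. Mumford, \emph{Abelian Varieties}, Oxford University Press, 1970.

\bibitem{PS} T. Polstra and I. Smirnov, Continuity of Hilbert--Kunz multiplicity and F-signature, \emph{Nagoya Math. J.} \textbf{239} (2020), 322--345.

\bibitem{Po} D. Popescu, General N\'eron desingularization and approximation, \emph{Nagoya Math. J.} \textbf{104} (1986), 85--115.

\bibitem{Sei} G. Seibert, Complexes with homology of finite length and Frobenius functors, \emph{J. Algebra} \textbf{125} (1989), 278--287.

\bibitem{Se} J.-P. Serre, \emph{Alg\`ebre locale. Multiplicit\'es}, Lecture Notes in Math. 11, Springer, 1965.

\bibitem{Sm} I. Smirnov, On semicontinuity of multiplicities in families, \emph{Doc. Math.} \textbf{25} (2020), 381--399.

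\bibitem{To} B. Totaro, Line bundles with partially vanishing cohomology, \emph{J. Eur. Math. Soc.} \textbf{15} (2013), 731--754.

\bibitem{Tu} K. Tucker, F-signature exists, \emph{Invent. Math.} \textbf{190} (2012), 743--765.

\end{thebibliography}

\end{document}
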